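\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Pd}{\check{\mathbb{P}}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\OS}{\mathscr{O}_S}
\newcommand{\OK}{\mathscr{O}_K}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main_theorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

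\title[Hyperplane sections good outside $S$]{Hyperplane sections of a smooth hypersurface \\ with good reduction outside $S$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y \subset \P^n$ be a smooth hypersurface of degree at least $3$ over a number field, of any dimension. We prove that only finitely many hyperplane sections of $Y$ have good reduction outside a given finite set of places $S$. Equivalently, the complement of the dual hypersurface has finitely many $S$-integral points. A monodromy theorem for arbitrary degenerations of hyperplane sections is established and combined with the Subspace Theorem, and an application to Diophantine equations in many variables is given.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be a number field, and let $Y \subset \P^n_K$, $n \geq 2$, be a smooth hypersurface of degree $d \geq 2$. The hyperplanes tangent to $Y$ form a geometrically irreducible hypersurface $Y^\vee$ in the dual space $\Pd^n$. It has an equation
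\[ \Delta(\xi_0, \dots, \xi_n) = 0, \qquad \Delta \in \OK[\xi_0, \dots, \xi_n], \quad \deg \Delta = d(d-1)^{n-1}. \]
Apart from finitely many primes depending on $Y$, the section of $Y$ by the hyperplane with coprime coordinates $\xi$ has bad reduction exactly at the primes dividing $\Delta(\xi)$. Thus, the Shafarevich finiteness problem for hyperplane sections of $Y$ is the problem of $S$-integral points on $\Pd^n \setminus Y^\vee$.

Little is known about integral points on the complement of an irreducible divisor in projective space. Faltings \cite{Faltings}, Zannier \cite{Zannier} and Levin \cite{Levin} treated branch loci of certain projections. The result closest to ours is that of Chen, Garcia-Fritz, Mathur and Pasten \cite{CGMP}, who prove finiteness for the duals of large classes of curves, including every smooth plane curve of degree at least $3$. This settles the problem for $n = 2$.

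For larger $n$, the Shafarevich conjecture for hypersurfaces, formulated by Javanpeykar and Loughran \cite{JL}, would confine the integral points to finitely many fibers of the moduli map. That conjecture is known for plane curves and for a short list of other degrees and dimensions \cite{JL, JLM}. The non-density theorem of Lawrence and Venkatesh \cite{LV} concerns the space of all hypersurfaces, and does not restrict to a prescribed subvariety. The theorem of Lawrence and Sawin \cite{LS} on hypersurfaces in abelian varieties uses the fundamental group of the ambient variety, while $Y$ is simply connected for $n \geq 3$. The general results of \cite{ELV, BM} bound the number of integral points of bounded height, but do not give finiteness.

In this article we solve the problem for every smooth hypersurface $Y$.

\subsection{The method of Corvaja and Zannier}
Birch and Merriman \cite{BirchMerriman} proved that binary forms of given degree and discriminant fall into finitely many classes. They pass to the splitting field, where the discriminant becomes a product of many factors and unit equations apply. Corvaja and Zannier \cite{CZ} proved Siegel's theorem by a geometric version of this step:
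\begin{itemize}
\item lift the integral points to an unramified cover with many points at infinity,
\item construct many functions vanishing to high order at each such point,
\item apply the Subspace Theorem to these functions.
\end{itemize}
Counts of sections vanishing along the boundary were developed in higher dimension by Levin \cite{Levin} and Autissier \cite{Autissier}, among others. Covers on which an irreducible boundary divisor breaks up were used by Faltings \cite{Faltings} and by Achenjang and Morrow \cite{AM}. The Diophantine part of our argument belongs to this line of work.

\subsection{Dual hypersurfaces via unramified covers}
The Subspace Theorem gives only non-density. To reach finiteness, one must produce suitable covers of \emph{every} positive-dimensional subvariety $Z$ of $\Pd^n \setminus Y^\vee$. Here Picard--Lefschetz theory is not enough. The monodromy group of $Z$ may be small, and the closure of $Z$ may meet $Y^\vee$ only at very singular sections, or with high tangency. The cohomology of the sections may even have finite monodromy along $Z$, as it does for the sections $x_0 = \lambda x_1$ of a Fermat hypersurface.

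We use instead the cohomology of $Y$ relative to a section. For any curve in $\Pd^n$ which runs into $Y^\vee$, we show that the classes coming from the singular section form a subspace with \emph{infinite} orbit under the monodromy of that curve (Theorem \ref{thm:orbit}). This forces every boundary divisor of every $Z$ to break into arbitrarily many components in suitable covers, and leads to the following.

\begin{main_theorem*}
Let $Y \subset \P^n_K$ be a smooth hypersurface of degree $d \geq 3$, with $n \geq 2$, and let $S$ be a finite set of places of $K$. Then $\Pd^n \setminus Y^\vee$ has only finitely many $S$-integral points. Equivalently, only finitely many hyperplanes over $K$ cut $Y$ in a section with good reduction outside $S$.
\end{main_theorem*}

The hypothesis $d \geq 3$ is necessary. For a quadric, $\Delta$ is a quadratic form, and the equation $\xi_0^2 - \xi_1\xi_2 + \xi_3^2 + \cdots + \xi_n^2 = 1$ has infinitely many integer solutions. Our proof is ineffective. It also makes essential use of the fixed ambient hypersurface $Y$, so it does not prove the conjecture of \cite{JL}.

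\subsection{Outline}
In \S\ref{sec:background}, we fix notation, make a reduction on $n$, and state the results we need from the literature. The monodromy theorem is proved in \S\ref{sec:degenerations}. In \S\ref{sec:covers}, we construct the covers and count sections on them. The Main Theorem is deduced in \S\ref{sec:subspace}, and \S\ref{sec:consequences} gives some consequences.

\section{Notations and Background}\label{sec:background}

\subsection{$S$-integral points}
We always assume $S$ contains the infinite places, and write $\OS$ for the ring of $S$-integers. Absolute values are normalized to satisfy the product formula. For a vector $\xi$ over $K$, put $\|\xi\|_v = \max_i |\xi_i|_v$ and $H(\xi) = \prod_v \|\xi\|_v$.

Let $G(x_0, \dots, x_n)$ be a form defining $Y$, of degree $d \geq 3$. Set $U = \Pd^n \setminus Y^\vee$ and $\delta = \deg \Delta$. For $\xi \in \Pd^n$, let $H_\xi$ be the corresponding hyperplane and $X_\xi = Y \cap H_\xi$. A point $\xi \in U(K)$ is \emph{$S$-integral} if $|\Delta(\xi)|_v = \|\xi\|_v^\delta$ for all $v \notin S$. For such a point, the product formula gives
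\begin{equation}\label{eq:integral}
\prod_{v \in S} \frac{|\Delta(\xi)|_v}{\|\xi\|_v^\delta} = H(\xi)^{-\delta}.
\end{equation}

The section $X_\xi$ has \emph{good reduction} at $v$ if the reductions of $Y$ and $H_\xi$ meet in a smooth variety of dimension $n-2$. The hyperplanes with smooth section form an open subscheme of $\Pd^n_{\OK}$ with generic fiber $U$, and this subscheme agrees with $\{\Delta \neq 0\}$ away from finitely many primes. So the two forms of the Main Theorem are equivalent. In proving it, we may enlarge $K$ and $S$ at will.

We may also add variables. This is the cyclic cover construction, which is applied to Shafarevich problems in \cite{JLM}.

\begin{lemma}\label{lemma:reduction}
It suffices to prove the Main Theorem when $2d$ divides $n+1$.
\end{lemma}
\begin{proof}
The form $G + x_{n+1}^d$ defines a smooth hypersurface $Y' \subset \P^{n+1}$. Let $\Delta'$ be the equation of its dual. If $f$ is the restriction of $G$ to $H_\xi$, the section of $Y'$ by the hyperplane $(\xi, 0)$ has equation $f + x_{n+1}^d$. This form is nonsingular if and only if $f$ is. Hence $\Delta'(\xi, 0)$ is a nonzero constant times a power of $\Delta(\xi)$. After enlarging $S$, the map $\xi \mapsto (\xi, 0)$ embeds the $S$-integral points for $Y$ into those for $Y'$. Now repeat.
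\end{proof}

From here through \S\ref{sec:subspace}, we assume
\[ n + 1 = cd, \quad c \text{ even}, \qquad \text{and set} \quad m = \dim Y = n-1, \quad p = n - c. \]
Thus $m$ is even and $m \geq 4$. We fix an embedding $\overline{K} \subset \C$.

\begin{theorem}[Subspace Theorem, {\cite[Ch.~7]{BG}}]\label{thm:subspace}
For each $v \in S$, let $L_{v,1}, \dots, L_{v,r}$ be linearly independent linear forms in $r$ variables over $K$. The points $y \in \P^{r-1}(K)$ with
\[ \prod_{v \in S} \prod_{j=1}^r \frac{|L_{v,j}(y)|_v}{\|y\|_v} \leq H(y)^{-r-1} \]
lie in finitely many hyperplanes.
\end{theorem}

\subsection{Residues}\label{subsec:residues}
Let $f$ be a nonsingular form of degree $d$ in $x = (x_1, \dots, x_N)$, over a field $k$ of characteristic $0$. Let $f_i = \partial f/\partial x_i$ and $\sigma = N(d-2)$. We write $\rho_f \colon k[x] \to k$ for the Grothendieck residue with denominators $f_1, \dots, f_N$. It vanishes on the ideal $(f_1, \dots, f_N)$ and on all forms of degree different from $\sigma$.

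Choose forms $b_{ij}(x,y)$ of degree $d-2$ with
\begin{equation}\label{eq:bezout}
f_i(x) - f_i(y) = \sum_j b_{ij}(x,y)(x_j - y_j).
\end{equation}
The \emph{Bezoutian} $B(x,y) = \det(b_{ij})$ is homogeneous of degree $\sigma$. We let $\rho_f^y$ denote $\rho_f$ applied in the variables $y$.

\begin{lemma}[Scheja--Storch \cite{SS}; see also {\cite[\S1.5]{CD}}]\label{lemma:bezoutian}
For every $P \in k[x]$,
\[ \rho_f^y \bigl( B(x,y) P(y) \bigr) \equiv P(x) \pmod{(f_1, \dots, f_N)}. \]
\end{lemma}

Now take $k = \C$ and $N \geq 3$, and let $X \subset \P^{N-1}$ be defined by $f$. Let $\Omega_N$ be the contraction of $dx_1 \wedge \cdots \wedge dx_N$ with the Euler vector field. We write $F^\bullet$ for the Hodge filtration and $\Res$ for the Poincar\'e residue. Cohomology has rational coefficients, extended to $\C$ when $F^\bullet$ is involved.

\begin{theorem}[Griffiths \cite{Griffiths}, Carlson--Griffiths \cite{CG}]\label{thm:griffiths}
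Let $a, b \geq 1$.
\begin{enumerate}[(i)]
\item The space $F^{N-1-a} H^{N-2}_{\mathrm{prim}}(X)$ consists of the classes $\Res(P\Omega_N/f^a)$ with $\deg P = ad - N$. In particular, it is zero if $ad < N$.
\item If $a + b = N$, $\deg P = ad - N$ and $\deg P' = bd - N$, then
\[ \int_X \Res \frac{P\Omega_N}{f^a} \cup \Res \frac{P'\Omega_N}{f^b} = \kappa\, \rho_f(PP'), \]
where $\kappa \neq 0$ depends only on $N$, $d$ and $a$.
\end{enumerate}
\end{theorem}

\subsection{Variations of mixed Hodge structure}\label{subsec:vmhs}
We use freely that morphisms of mixed Hodge structures are strict for $F^\bullet$. Let $C^*$ be a smooth connected complex algebraic curve. We also need the following facts, from Deligne \cite[\S4.2]{Deligne} for (H1) and from Steenbrink and Zucker \cite{SZ} for the rest.
\begin{enumerate}
\item[(H1)] The cohomology of a smooth projective family over $C^*$ is a semisimple local system.
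\item[(H2)] The cohomology of the complement of a relatively smooth divisor in such a family is an admissible variation of mixed Hodge structure, with quasi-unipotent local monodromy. Admissibility is preserved by duals, tensor products, subvariations and quotients.
\item[(H3)] (Theorem of the fixed part.) The global flat sections of an admissible variation form a constant subvariation of mixed Hodge structure.
\item[(H4)] At a puncture with unipotent monodromy, the Hodge filtration of an admissible variation extends to subbundles of the canonical extension. These induce the corresponding extensions on the graded pieces of the weight filtration.
\end{enumerate}

\section{Degenerations of hyperplane sections}\label{sec:degenerations}

In this section we work over $\C$. The groups
\[ \cH_\xi = H^m(Y, X_\xi) = H^m_c(Y \setminus X_\xi), \qquad \cV_\xi = H^{m-1}(X_\xi) \]
are the stalks of constructible sheaves $\cH$ and $\cV$ on $\Pd^n$, which are local systems on $U$. Since $m-1$ is odd, $H^{m-1}(Y) = 0$. So there is an exact sequence of sheaves, whose stalk at any $\xi$ is
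\begin{equation}\label{eq:sequence}
0 \longrightarrow \cV_\xi \longrightarrow \cH_\xi \longrightarrow H^m(Y) \longrightarrow H^m(X_\xi).
\end{equation}

A \emph{degeneration} is a morphism $\xi \colon C \to \Pd^n$, where $C$ is a smooth connected algebraic curve, such that $\xi^{-1}(Y^\vee)$ consists of a single point $0$. No transversality is assumed. Put $C^* = C \setminus \{0\}$, and write $X_t$, $\cH_t$ for $X_{\xi(t)}$, $\cH_{\xi(t)}$. Near $0$ we also use $t$ as a local coordinate. For small $t \neq 0$ there are specialization maps, and we define
\[ \cP = \operatorname{im}(\cH_0 \to \cH_t), \qquad \cI = \operatorname{im}(\cV_0 \to \cV_t), \qquad A = \ker\bigl(H^m(Y) \to H^m(X_0)\bigr). \]
Here $A$ is a Hodge substructure of $H^m(Y)$, and the local monodromy at $0$ fixes $\cP$ pointwise. From \eqref{eq:sequence},
\begin{equation}\label{eq:PIA}
\cP \cap \cV_t = \cI, \qquad \cP/\cI \cong A.
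\end{equation}
The goal of this section is the following.

\begin{theorem}\label{thm:orbit}
For every degeneration, the subspace $\cP \subset \cH_t$ has infinite orbit under $\pi_1(C^*, t)$.
\end{theorem}

The idea is to follow one class of $Y$ along the family. If the orbit is finite, the derivative of that class has no vanishing periods. Residue duality then produces a vector field which trivializes the family at a singular point of $X_0$, and this is impossible.

After permuting coordinates and shrinking $C$, the hyperplane $H_{\xi(t)}$ has an equation $x_0 = L_t(x)$, where $x = (x_1, \dots, x_n)$. Then $X_t \subset \P^{n-1}$ is defined by
\begin{equation}\label{eq:f}
f(x) = G(L_t(x), x), \qquad \text{and} \qquad \frac{\partial f}{\partial t} = \ell \cdot \frac{\partial G}{\partial x_0}(L_t(x), x), \quad \text{where } \ell = \frac{\partial L_t}{\partial t}.
\end{equation}
We regard $f$ and the linear form $\ell$ as elements of $\OO[x]$, where $\OO = \C\{t\}$.

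\subsection{An extremal class}
Since $cd = n+1$, the form $\omega = \Omega_{n+1}/G^c$ is a regular $n$-form on $W = \P^n \setminus Y$. By Theorem \ref{thm:griffiths}(i), the class $\alpha = \Res \omega$ lies in $F^p H^m(Y)$. For $t \neq 0$, the variety $X_t$ has odd dimension, so its middle cohomology is primitive. The same theorem, with $N = n$ and $a = c-1$, therefore gives
\begin{equation}\label{eq:FpV}
F^p \cV_t = 0 \qquad (t \neq 0).
\end{equation}

\begin{lemma}\label{lemma:special}
The section $X_0$ has finitely many singular points, and $\alpha \in A_\C$.
\end{lemma}
\begin{proof}
At a singular point of $X_0$, the gradient of $G$ is a nonzero multiple of $\xi(0)$, so $\partial G/\partial x_0 \neq 0$ there. A projective set which misses a hypersurface is finite.

Let $X'$ be a general hyperplane section of $X_0$. It is a smooth hypersurface of degree $d$ in $\P^{n-2}$, and it lies in the smooth locus of $X_0$. As $X_0 \setminus X'$ is affine of dimension $m-1$, the Gysin map
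\[ H^{m-2}(X')(-1) = H^m_{X'}(X_0) \longrightarrow H^m(X_0) \]
is a surjective morphism of mixed Hodge structures. Because $d \geq 3$, we have $(c-1)d < n-1$. So $F^{p-1}H^{m-2}_{\mathrm{prim}}(X') = 0$ by Theorem \ref{thm:griffiths}(i). The remaining class in $H^{m-2}(X')$ has type $(\frac{m}{2}-1, \frac{m}{2}-1)$, and $p - \frac{m}{2} = c(\frac{d}{2} - 1) > 0$. Hence $F^p H^m(X_0) = 0$, and $\alpha$ restricts to zero on $X_0$.
\end{proof}

For $t \neq 0$, put $W_t = W \cap H_{\xi(t)}$. The form $\omega$ restricts to zero on $W_t$ for reasons of dimension, so it defines a class in $H^n(W, W_t; \C)$. The residue map
\[ H^n(W, W_t) \longrightarrow H^m(Y, X_t)(-1) \]
is flat, and is a morphism of mixed Hodge structures. Let $\tilde\alpha(t) \in \cH_{t,\C}$ be the residue of $\omega$. It is a lift of $\alpha$, holomorphic in $t \in C^*$. The next lemma computes Griffiths' infinitesimal invariant of this lift.

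\begin{lemma}\label{lemma:derivative}
We have $\tilde\alpha(t) \in F^p \cH_t$. Near $0$, its Gauss--Manin derivative is
\[ \nabla_{\partial/\partial t}\, \tilde\alpha = \pm \theta, \qquad \theta = \Res \frac{\ell\, \Omega_n}{f^c} \in \cV_{t,\C}. \]
\end{lemma}
\begin{proof}
The inclusion of $\Omega^\bullet_{\P^n}(\log Y)$, with its Hodge filtration, into $\Omega^\bullet_{\P^n}(*Y)$, filtered by order of pole, is a filtered quasi-isomorphism \cite[3.1.11]{Deligne}. The same holds for $X_t \subset H_{\xi(t)}$. The two are compatible with restriction, since $H_{\xi(t)}$ is transverse to $Y$. Taking cones, we see that the order of pole computes the Hodge filtration of $H^n(W, W_t)$. As $\omega$ has a pole of order $c$, its class lies in $F^{n-c+1} = F^{p+1}$, and its residue lies in $F^p$.

Let $\Gamma$ be a relative $n$-cycle of $(W, W_t)$, with boundary $\gamma \subset W_t = \P^{n-1} \setminus X_t$. Its flat transport to a nearby $t'$ is obtained by adding the chain swept out by the points $(L_s(x) : x)$, for $x \in \gamma$ and $s$ running from $t$ to $t'$. Under $(s, x) \mapsto (L_s(x) : x)$, the form $\omega$ pulls back to $-ds \wedge \ell\, \Omega_n/f^c$. Hence
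\[ \frac{d}{dt} \int_\Gamma \omega = \pm \int_\gamma \frac{\ell\, \Omega_n}{f^c}. \]
Residues commute up to sign with the connecting maps of the pairs $(W, W_t)$ and $(Y, X_t)$, so the formula follows.
\end{proof}

\subsection{Consequences of a finite orbit}
In this subsection we assume:
\begin{itemize}
\item[$(*)$] $\cP$ is stable under $\pi_1(C^*, t)$, and the local monodromy of $\cH$ at $0$ is unipotent.
\end{itemize}
Then $\cP$ and $\cI$ extend to local subsystems on $C^*$, which are constant on a punctured disc about $0$.

\begin{lemma}\label{lemma:fixed}
Assume $(*)$, and let $\iota_1, \dots, \iota_s$ be a basis of $\cI$. Then $\theta = \sum_i c_i(t) \iota_i$ near $0$, with $c_i \in \OO$.
\end{lemma}
\begin{proof}
By (H2) and Poincar\'e duality, $\cH$ is an admissible variation on $C^*$. Let $\cH' \subset \cH$ be the preimage of $A$. It is a subvariation, with graded pieces $\cV$ in weight $m-1$ and $A$ in weight $m$. By Lemmas \ref{lemma:special} and \ref{lemma:derivative}, $\tilde\alpha$ is a section of $F^p\cH'$. By \eqref{eq:PIA}, $\cH' = \cP + \cV$ and $\cH'/\cP \cong \cV/\cI$. So (H1) provides a flat map
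\[ \psi \colon \cH' \longrightarrow \cV, \qquad \ker \psi = \cP. \]

We claim that $\psi(\tilde\alpha)$ is flat. Let $M$ be the space of all flat maps $\cH' \to \cV$. By (H3), it is a constant subvariation of $\Hom(\cH', \cV)$. Therefore evaluation
\[ \ev \colon \cH' \longrightarrow M^\vee \otimes \cV \]
is a morphism of variations of mixed Hodge structure. Its image $\cQ$ is a semisimple local system by (H1). Let $\cQ^0 \subset \cQ$ be the constant subvariation of global flat sections.

The quotient $\cQ/\ev(\cV)$ is a quotient of $A$, hence constant. By semisimplicity, $\cQ^0$ maps onto it. By strictness, there is a flat section $\beta \in F^p\cQ^0$ with the same image in $\cQ/\ev(\cV)$ as $\alpha$. At every point of $C^*$, strictness and \eqref{eq:FpV} now give
\[ \ev(\tilde\alpha) - \beta \in F^p\cQ \cap \ev(\cV_\C) = \ev(F^p\cV) = 0. \]
So $\ev(\tilde\alpha)$ is flat. Evaluating at $\psi \in M$ proves the claim.

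Since $\psi(\cH') = \psi(\cV)$ and $\cV$ is semisimple, we have $\psi(\tilde\alpha) = \psi(w)$ for some global flat section $w$ of $\cV_\C$. If $e_j$ is a basis of $\cP$, then on a punctured disc about $0$,
\begin{equation}\label{eq:lift}
\tilde\alpha - w = \sum_j u_j(t) e_j,
\end{equation}
with $u_j$ holomorphic. By (H4) and \eqref{eq:FpV}, the extension of $F^p\cH'$ across $0$ maps isomorphically onto $F^pA \otimes \OO$. So $\tilde\alpha$ is a section of the canonical extension of $\cH'$, as is $w$. The $e_j$ form part of a frame of that extension, and hence $u_j \in \OO$.

Differentiating \eqref{eq:lift} gives $\pm\theta = \sum_j u_j'(t) e_j$. Thus $\theta$ has coefficients in $\OO$, and it takes values in $(\cP \cap \cV)_\C = \cI_\C$.
\end{proof}

We now apply \S\ref{subsec:residues} to $f$ over the fraction field of $\OO$, with $N = n$ and $\sigma = n(d-2)$.

\begin{lemma}\label{lemma:integrality}
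Assume $(*)$. Then $\rho_f(\ell P) \in \OO$ for every $P \in \OO[x]$.
\end{lemma}
\begin{proof}
We may assume that $P$ is homogeneous of degree $\sigma - 1 = (n-c)d - n$. Put $\eta = \Res(P\Omega_n/f^{n-c})$. By Theorem \ref{thm:griffiths}(ii) and Lemma \ref{lemma:fixed},
\[ \kappa\, \rho_f(\ell P) = \int_{X_t} \theta \cup \eta = \sum_i c_i(t) \int_{X_t} \iota_i \cup \eta. \]
So it suffices to show that each of the last integrals is holomorphic at $t = 0$.

Let $X_0^{\mathrm{sm}}$ be the smooth locus of $X_0$. Its complement is finite by Lemma \ref{lemma:special}, so the map
\[ H_{m-1}(X_0^{\mathrm{sm}}) \cong H^{m-1}_c(X_0^{\mathrm{sm}}) \longrightarrow H^{m-1}(X_0) \]
is surjective. Near a compact subset of $X_0^{\mathrm{sm}}$, the family $X_t$ is differentiably trivial. Hence $\iota_i$ is Poincar\'e dual to a cycle on $X_t$ obtained by moving a rational cycle $\gamma_i$ of $X_0^{\mathrm{sm}}$. Let $T_i \subset \P^{n-1} \setminus X_0$ be a tube over $\gamma_i$. For all small $t$, it avoids $X_t$ and is a tube over the moved cycle. Up to a constant factor, $\int_{X_t} \iota_i \cup \eta$ thus equals $\int_{T_i} P\Omega_n/f^{n-c}$, which is holomorphic at $0$.
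\end{proof}

\begin{lemma}\label{lemma:jacobian}
Assume $(*)$, and let $J = (f_1, \dots, f_n) \subset \OO[x]$. Then $x_j^\sigma \ell \in J$ for every $j$.
\end{lemma}
\begin{proof}
Choose the $b_{ij}$ of \eqref{eq:bezout} in $\OO[x,y]$. By Cramer's rule, $(x_j - y_j)B$ lies in the ideal of $\OO[x,y]$ generated by the $f_i(x) - f_i(y)$. So there are $g_i \in \OO[x,y]$ with
\[ (x_j^\sigma - y_j^\sigma) B(x,y) = \sum_i g_i(x,y) \bigl( f_i(x) - f_i(y) \bigr). \]
Multiply by $\ell(y)$ and apply $\rho_f^y$. The multiples of $f_i(y)$ are killed. So is $y_j^\sigma \ell(y) B$, all of whose terms have degree greater than $\sigma$ in $y$. We obtain
\[ x_j^\sigma \, \rho_f^y \bigl( B\, \ell(y) \bigr) = \sum_i \rho_f^y \bigl( g_i\, \ell(y) \bigr) f_i(x). \]
The right side lies in $J$, by Lemma \ref{lemma:integrality}. On the left, $\rho_f^y(B\,\ell(y))$ is a linear form in $x$. By Lemma \ref{lemma:bezoutian}, it is congruent to $\ell$ modulo the $f_i$, over the fraction field of $\OO$. The $f_i$ have degree $d - 1 \geq 2$, so this linear form equals $\ell$.
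\end{proof}

\subsection{The orbit is infinite}
The last step is a classical argument on ideals stable under a derivation, in the style of Seidenberg \cite{Seidenberg}.

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Suppose the orbit is finite. Then a normal subgroup of finite index in $\pi_1(C^*, t)$ stabilizes $\cP$. Replace $C$ by a finite branched cover which dominates the corresponding cover of $C^*$, and on which the local monodromy above $0$ is unipotent. Delete all but one of the points above $0$. This does not change $\cP$, and $(*)$ now holds.

Let $z \in \C^n \setminus \{0\}$ represent a singular point of $X_0$, and let $R$ be the local ring of $\OO[x]$ at the point $t = 0$, $x = z$. Then $JR \neq R$, and some $x_j$ is a unit of $R$. By Lemma \ref{lemma:jacobian} and \eqref{eq:f}, we may write $\partial f/\partial t = \sum_i a_i f_i$ with $a_i \in R$. The derivation
\[ \tau = \frac{\partial}{\partial t} - \sum_i a_i \frac{\partial}{\partial x_i} \]
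of $R$ satisfies $\tau(t) = 1$ and $\tau(f) = 0$. Differentiating the second identity with respect to $x_h$ gives $\tau(f_h) = \sum_i (\partial a_i/\partial x_h) f_i$. Hence $\tau(JR) \subset JR$.

On the other hand, $f$ is nonsingular over the fraction field of $\OO$, so $t^e x_j^e \in J$ for some $e \geq 1$. Thus $t^e \in JR$, and then $e! = \tau^e(t^e) \in JR$. This is a contradiction.
\end{proof}

\begin{remark}
The hypothesis $d \geq 3$ entered in Lemma \ref{lemma:special} and in the last line of the proof of Lemma \ref{lemma:jacobian}.
\end{remark}

\section{Covers with many boundary components}\label{sec:covers}

We continue to work over $\C$. Let $\overline{Z}$ be a smooth connected projective variety of dimension $q \geq 1$, and let $\mu \colon \overline{Z} \to \Pd^n$ be generically finite onto its image. Suppose that $D = \mu^{-1}(Y^\vee)$ is a simple normal crossings divisor, with components $D_i$. Put $Z = \overline{Z} \setminus D$, and let $L$ be the divisor class of $\mu^*\OO(1)$.

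By a \emph{cover} $\pi \colon Z' \to \overline{Z}$, we mean the normalization of $\overline{Z}$ in a connected finite \'etale Galois cover of $Z$. A \emph{boundary component} of $Z'$ is an irreducible component of $\pi^{-1}(D)$. Let $\nu_i(\pi)$ be the number of boundary components above $D_i$.

\subsection{Components above a divisor}

\begin{lemma}\label{lemma:disjoint}
The boundary components above a given $D_i$ are pairwise disjoint. In particular, each point of $Z'$ lies on at most $q$ boundary components.
\end{lemma}
\begin{proof}
Take a polydisc in $\overline{Z}$ in which $D$ is a union of coordinate hyperplanes. A connected finite cover of the complement of $D$ in this polydisc is dominated by a Kummer cover. So each connected component of the preimage of the polydisc in $Z'$ is the quotient of a polydisc by a finite diagonal group. In it, the preimage of $D_i$ is empty or is the image of a single coordinate hyperplane. Thus $\pi^{-1}(D_i)$ is locally irreducible.
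\end{proof}

\begin{proposition}\label{prop:split}
For every $\nu$, there is a cover with $\nu_i(\pi) \geq \nu$ for all $i$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the local system on $Z$ whose fibers are the groups $H^m(Y, X_\xi; \Z)$ modulo torsion. Let $\Gamma_N$ be the monodromy group of $\Lambda/N\Lambda$, and let $\pi_N$ be the corresponding cover. It is enough to show that $\nu_i(\pi_N) \to \infty$ as $N \to \infty$, for each $i$.

Choose a dense Zariski open set $D_i^\circ \subset D_i$ which misses the other components of $D$, and on which $\mu^*\cH$ is locally constant. Let $T^*$ be a punctured tubular neighborhood of $D_i^\circ$. The boundary components above $D_i$ correspond to the connected components of $\pi_N^{-1}(T^*)$. So $\nu_i(\pi_N)$ is the index in $\Gamma_N$ of the image of $\pi_1(T^*)$.

Choose a smooth connected locally closed algebraic curve $C \subset \overline{Z}$ which meets $D$ only at one point $0 \in D_i^\circ$, transversally. Then $\mu|_C$ is a degeneration. Let $\cP \subset \cH_t$ be the associated subspace, for a base point $t \in C^* \cap T^*$ near $0$. If $j \colon Z \hookrightarrow \overline{Z}$ is the inclusion, the specialization map $\cH_0 \to \cH_t$ is the stalk at $0$ of the morphism of local systems
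\[ (\mu^*\cH)|_{D_i^\circ} \longrightarrow (j_*j^*\mu^*\cH)|_{D_i^\circ}. \]
Its image $\cP$ is therefore stable under $\pi_1(T^*, t)$. By Theorem \ref{thm:orbit}, $\cP$ has infinite orbit under $\pi_1(C^*, t)$, and so under $\pi_1(Z, t)$.

Take $\nu$ distinct translates of $\cP$. They meet $\Lambda_t$ in distinct saturated sublattices, and these have distinct images in $\Lambda_t/N\Lambda_t$ for all large $N$. For such $N$, the image of $\cP \cap \Lambda_t$ in $\Lambda_t/N\Lambda_t$ has at least $\nu$ translates under $\Gamma_N$. Its stabilizer contains the image of $\pi_1(T^*)$, so $\nu_i(\pi_N) \geq \nu$.
\end{proof}

\subsection{Counting sections}
When there are many boundary components, vanishing along one of them imposes few conditions. It is important below that $\nu$ does not depend on the cover.

\begin{lemma}\label{lemma:count}
For every integer $b \geq 1$ there is a number $\nu$ with the following property. Let $\pi$ be a cover with all $\nu_i(\pi) \geq \nu$, and let $k$ be sufficiently large. Let $E$ be a boundary component, with ramification index $e$. Then the sections in $H^0(Z', k\pi^*L)$ which vanish to order at least $ebk$ along $E$ form a subspace of codimension at most $\frac{1}{2q} h^0(Z', k\pi^*L)$.
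\end{lemma}
\begin{proof}
Fix an ample divisor $L_1$ on $\overline{Z}$ such that $L_1$, $L_1 - L$ and all the $L_1 + D_i$ are base point free. Suppose $E$ lies above $D_i$, and let $g$ be the degree of $E \to D_i$. Since the cover is Galois, $eg = \deg \pi/\nu_i(\pi)$.

For $s \geq 0$, the sheaf $\cG_s = \OO_{Z'}(-sE)/\OO_{Z'}(-(s+1)E)$ is torsion-free of rank one on $E$. By Lemma \ref{lemma:disjoint}, $\pi^*D_i = eE$ in a neighborhood of $E$. Hence $\cG_{s+je} \cong \cG_s(-j\pi^*D_i)$, and the codimension in question is at most
\[ \sum_{s=0}^{e-1} \sum_{j=0}^{bk-1} h^0 \bigl( E, \cG_s(\pi^*(kL - jD_i)) \bigr). \]
For $0 \leq j < bk$, the divisor
\[ (b+1)kL_1 - (kL - jD_i) = k(L_1 - L) + j(L_1 + D_i) + (bk - j)L_1 \]
is base point free. Multiplying by a section of it which is nonzero on $D_i$, we bound each term of the sum by
\[ h^0 \bigl( E, \cG_s((b+1)k\pi^*L_1) \bigr) = g\,(L_1^{q-1} \cdot D_i) \frac{((b+1)k)^{q-1}}{(q-1)!} + o(k^{q-1}). \]
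The error term is independent of $j$, and only $e$ sheaves $\cG_s$ occur.

Since $L$ is nef and big, $h^0(Z', k\pi^*L) = \deg \pi \cdot (L^q) k^q/q! + o(k^q)$. As $k \to \infty$, the ratio of the codimension to this number thus has upper limit at most
\[ \frac{q\,b\,(b+1)^{q-1} (L_1^{q-1} \cdot D_i)}{\nu_i(\pi)\,(L^q)}. \]
Only $\nu_i(\pi)$ depends on the cover, so we may choose $\nu$ to make this less than $1/2q$ for all $i$.
\end{proof}

\section{Finiteness of integral points}\label{sec:subspace}

\begin{proof}[Proof of the Main Theorem]
By Lemma \ref{lemma:reduction}, we may keep the assumption on $n$ made in \S\ref{sec:background}. Suppose there are infinitely many $S$-integral points. Their Zariski closure has an irreducible component of dimension $q \geq 1$. The integral points are dense in this component, so it is geometrically irreducible. It is not contained in $Y^\vee$. Let $\mu \colon \overline{Z} \to \Pd^n$ be a resolution of it over $K$, chosen so that $\mu^{-1}(Y^\vee)$ has simple normal crossings. We use the notation of \S\ref{sec:covers}. The points $z \in Z(K)$ for which $\mu(z)$ is $S$-integral are Zariski dense.

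Let $b$ be four times the largest multiplicity of a component $D_i$ in the divisor of $\mu^*\Delta$. By Proposition \ref{prop:split}, we may fix a cover $\pi \colon Z' \to \overline{Z}$ and an integer $k$ for which the conclusion of Lemma \ref{lemma:count} holds. We may assume $r = h^0(Z', k\pi^*L) \geq 2$. The cover is defined over $\overline{K}$. After enlarging $K$, the cover and all its boundary components are defined over $K$. We proceed in three steps.

\medskip
\emph{Step 1: Lifting the points.} This is the Chevalley--Weil argument. After enlarging $S$, the proper morphism $Z \to U$ extends to a proper morphism of models over $\OS$, where the model of $U$ is $\{\Delta \neq 0\}$. Likewise $\pi^{-1}(Z) \to Z$ extends to a finite \'etale morphism. By properness, our points $z$ extend to $\OS$-points. The points of $Z'$ above them are then defined over extensions of $K$ of bounded degree, unramified outside $S$. By the Hermite--Minkowski theorem, there are finitely many such extensions.

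Enlarging $K$ and $S$ once more, we obtain a Zariski dense set $\Sigma \subset Z'(K)$ whose points $z$ all have $S$-integral image $\xi(z) = \mu(\pi(z))$.

\medskip
\emph{Step 2: Choosing bases.} Write $\Delta$ also for its pullback to $Z'$, a section of $\delta\pi^*L$. Let $\lambda$ be a set of at most $q$ boundary components, and let $Z'_\lambda$ be the complement in $Z'$ of all the other boundary components. By Lemma \ref{lemma:disjoint}, these finitely many open sets cover $Z'$.

Put $r' = \lceil r/2 \rceil$. By Lemma \ref{lemma:count}, the sections satisfying the vanishing condition of that lemma along every $E \in \lambda$ form a subspace of dimension at least $r'$. By the choice of $b$ and the normality of $Z'$, such sections are divisible by $\Delta^{4k}$ on $Z'_\lambda$. So we may choose a $K$-basis $s_{\lambda,1}, \dots, s_{\lambda,r}$ of $H^0(Z', k\pi^*L)$ whose first $r'$ members have this divisibility.

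For $v \in S$, give the multiples of $\pi^*L$ the metrics pulled back from the standard $v$-adic metric on $\OO(1)$. Thus $\|\Delta(z)\|_v = |\Delta(\xi(z))|_v/\|\xi(z)\|_v^\delta$. The compact space $Z'(K_v)$ is a finite union of compact sets, each contained in some $Z'_\lambda$. Hence, for every $z \in Z'(K_v)$ there is a $\lambda = \lambda(z,v)$ with
\begin{equation}\label{eq:local}
\prod_{j=1}^r \|s_{\lambda,j}(z)\|_v \ll \|\Delta(z)\|_v^{4kr'}.
\end{equation}
Here and below, implied constants do not depend on $z$.

\medskip
\emph{Step 3: Applying the Subspace Theorem.} A basis of $H^0(Z', k\pi^*L)$ defines a morphism $\Phi \colon Z' \to \P^{r-1}$, whose image lies in no hyperplane. The $s_{\lambda,j}$ correspond to independent linear forms $L_{\lambda,j}$. Since $\Phi^*\OO(1) = k\pi^*L$, we have
\[ \frac{|L_{\lambda,j}(\Phi(z))|_v}{\|\Phi(z)\|_v} \asymp \|s_{\lambda,j}(z)\|_v, \qquad H(\Phi(z)) \asymp H(\xi(z))^k. \]
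Replacing $\Sigma$ by a dense subset, we may assume that $\lambda(z,v) = \lambda(v)$ is independent of $z \in \Sigma$. Multiply \eqref{eq:local} over $v \in S$ and apply \eqref{eq:integral}. For $z \in \Sigma$, this gives
\[ \prod_{v \in S} \prod_{j=1}^r \frac{|L_{\lambda(v),j}(\Phi(z))|_v}{\|\Phi(z)\|_v} \ll H(\xi(z))^{-4kr'\delta} \ll H(\Phi(z))^{-2r}. \]
Since $2r > r+1$, Theorem \ref{thm:subspace} applies to all $z \in \Sigma$ of sufficiently large height. These points therefore lie in a proper closed subset of $Z'$. By Northcott's theorem, the remaining points lie in finitely many fibers of the nonconstant map $\mu \circ \pi$. This contradicts the density of $\Sigma$.
\end{proof}

\section{Consequences and an Application}\label{sec:consequences}

\subsection{Flags of linear sections}
A smooth hyperplane section of $Y$ is again a smooth hypersurface of degree $d$. So the Main Theorem may be applied repeatedly.

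\begin{corollary}
Let $Y \subset \P^n_K$ be a smooth hypersurface of degree at least $3$, and let $1 \leq j \leq n-1$. There are only finitely many flags $H_1 \supset \cdots \supset H_j$ of linear subspaces over $K$, with $H_i$ of codimension $i$, such that every $Y \cap H_i$ has good reduction outside $S$.
\end{corollary}
\begin{proof}
There are finitely many choices for $H_1$. For each of them, apply induction to the hypersurface $Y \cap H_1 \subset H_1$.
\end{proof}

\subsection{Relation to the Thue--Mahler theorem}
The Main Theorem shows that the irreducible form $\Delta$, in any number of variables, behaves like a binary form in the theorem of Thue and Mahler.

\begin{corollary}
Let $\Delta$ define the dual of a smooth hypersurface of degree at least $3$ in $\P^n_K$.
\begin{enumerate}[(i)]
\item For each $a \in K^\times$, the equation $\Delta(\xi) = a$ has finitely many solutions $\xi \in \OS^{n+1}$.
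\item If $K = \Q$, the greatest prime factor of $\Delta(\xi)$ tends to infinity as $\xi$ runs over the primitive vectors in $\Z^{n+1}$ with $\Delta(\xi) \neq 0$.
\end{enumerate}
\end{corollary}
\begin{proof}
If $\xi \in \OS^{n+1}$ and $\Delta(\xi) \in \OS^\times$, then $\xi$ defines an $S$-integral point. For (i), enlarge $S$ so that $a$ is a unit, and note that each point of $\Pd^n$ accounts for at most $\deg \Delta$ solutions. For (ii), let $S$ consist of $\infty$ and the primes below a given bound.
\end{proof}

\begin{example}
The dual of the Fermat cubic $x_0^3 + \cdots + x_n^3 = 0$ is defined by
\[ \Delta(\xi) = \prod_{\varepsilon \in \{\pm 1\}^n} \bigl( \xi_0^{3/2} + \varepsilon_1 \xi_1^{3/2} + \cdots + \varepsilon_n \xi_n^{3/2} \bigr), \]
an absolutely irreducible form of degree $3 \cdot 2^{n-1}$ with integer coefficients. The case $n = 2$ is the sextic treated in \cite{CGMP}. For every $n \geq 2$, this form takes each nonzero value only finitely often on $\Z^{n+1}$.
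\end{example}

\begin{thebibliography}{99}

\bibitem{AM} N.~T.~Achenjang and J.~S.~Morrow, \emph{Integral points on varieties with infinite \'etale fundamental group}, arXiv:2212.06210.

\bibitem{Autissier} P.~Autissier, \emph{G\'eom\'etrie, points entiers et courbes enti\`eres}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 221--239.

\bibitem{BirchMerriman} B.~J.~Birch and J.~R.~Merriman, \emph{Finiteness theorems for binary forms with given discriminant}, Proc. London Math. Soc. (3) \textbf{24} (1972), 385--394.

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BM} Y.~Brunebarbe and M.~Maculan, \emph{Counting integral points of bounded height on varieties with large fundamental group}, J. Reine Angew. Math. \textbf{807} (2024), 31--53.

\bibitem{CG} J.~A.~Carlson and P.~A.~Griffiths, \emph{Infinitesimal variations of Hodge structure and the global Torelli problem}, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers 1979, Sijthoff \& Noordhoff, 1980, 51--76.

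\bibitem{CD} E.~Cattani and A.~Dickenstein, \emph{Introduction to residues and resultants}, Solving polynomial equations, Springer, 2005, 1--61.

\bibitem{CGMP} R.~C.~Chen, N.~Garcia-Fritz, S.~Mathur, and H.~Pasten, \emph{Towards Lang--Vojta via degeneration}, arXiv:2602.06956.

\bibitem{CZ} P.~Corvaja and U.~Zannier, \emph{A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002), 267--271.

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{ELV} J.~S.~Ellenberg, B.~Lawrence, and A.~Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, arXiv:2109.01043.

\bibitem{Faltings} G.~Faltings, \emph{A new application of Diophantine approximations}, A panorama of number theory, Cambridge University Press, 2002, 231--246.

\bibitem{Griffiths} P.~A.~Griffiths, \emph{On the periods of certain rational integrals, I, II}, Ann. of Math. (2) \textbf{90} (1969), 460--541.

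\bibitem{JL} A.~Javanpeykar and D.~Loughran, \emph{Complete intersections: moduli, Torelli, and good reduction}, Math. Ann. \textbf{368} (2017), 1191--1225.

\bibitem{JLM} A.~Javanpeykar, D.~Loughran, and S.~Mathur, \emph{Good reduction and cyclic covers}, arXiv:2009.01831.

\bibitem{LS} B.~Lawrence and W.~Sawin, \emph{The Shafarevich conjecture for hypersurfaces in abelian varieties}, Ann. of Math. (2) \textbf{202} (2025), 857--1000.

\bibitem{LV} B.~Lawrence and A.~Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. \textbf{221} (2020), 893--999.

\bibitem{Levin} A.~Levin, \emph{Generalizations of Siegel's and Picard's theorems}, Ann. of Math. (2) \textbf{170} (2009), 609--655.

\bibitem{SS} G.~Scheja and U.~Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. \textbf{278/279} (1975), 174--190.

\bibitem{Seidenberg} A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967), 22--42.

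\bibitem{SZ} J.~Steenbrink and S.~Zucker, \emph{Variation of mixed Hodge structure, I}, Invent. Math. \textbf{80} (1985), 489--542.

\bibitem{Zannier} U.~Zannier, \emph{On the integral points on the complement of ramification-divisors}, J. Inst. Math. Jussieu \textbf{4} (2005), 317--330.

\end{thebibliography}

\end{document}
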